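# Convergence of the immersed boundary method for a moving elastic membrane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Peskin's finite-difference immersed boundary method converges for the fully coupled nonlinear problem of a closed elastic membrane in a periodic Navier–Stokes or Stokes fluid, in two and three dimensions. The scheme is fully discrete, the width of the discrete delta function is proportional to the mesh size $h$, and no filtering is used. On any time interval on which the exact solution is piecewise smooth, the error is $O(h^{1/2})$ for the membrane in $H^1$ and for the velocity in $L^2$.

## 1. Introduction

The immersed boundary (IB) method [15] was introduced in 1972. It couples a fluid on a fixed grid to moving elastic markers through a discrete delta function. Its convergence for a moving membrane has remained open. In October 2025, Milewski and Peskin [13] wrote: "Numerical convergence to the fully coupled equations is still unproved."

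### Previous results

- Mori [14] proved convergence of the velocity for the two-dimensional stationary Stokes problem with a prescribed curve and force. He also treated a simple small-amplitude dynamic problem. Liu and Mori [11, 12] refined the stationary estimates, and Saito and Sugitani [16] treated a finite element version.
- Tong [17] studied a mollified, spatially continuous model for a string in two-dimensional Stokes flow. He proved convergence with rates in two cases: under assumed uniform bounds on the approximate solutions, or after adding a Fourier filter to the model.
- Milewski and Peskin [13] proved convergence of a fully discrete scheme for one elastically bound particle in a two-dimensional Navier–Stokes fluid. Their delta function has fixed width, so the limiting force is not singular.
- For other methods, Beale [3] analysed the immersed interface method with the boundary motion given. Fernández, Li and Olshanskii [9] proved convergence of a semidiscrete CutFEM of degree at least three for a fluid coupled to a thick solid. Their high order gives Lipschitz control of the computed interface through inverse inequalities.

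### What is new

Theorem 1 proves convergence of the fully discrete IB method to the sharp-interface solution, with the membrane position unknown. It allows large deformations, fluid inertia, nonlinear elasticity and three dimensions. It makes no assumption on the computed solution. To my knowledge, this was not known even for a Hookean string in two-dimensional Stokes flow.

The order proved is $1/2$. Computations indicate order one in weaker norms, and I do not prove that.

### Method

There are two obstacles. First, the exact velocity has a kink at the membrane. Its interpolation error has size $h$ and varies on the scale $h$, so the truncation error in the elastic energy norm need not tend to zero. Second, an $H^1$ error of size $h^{1/2}$ does not prevent the computed membrane from folding or its markers from clustering.

Parts of the approach resemble the idea used by Bruno, Domínguez and Sayas [5] to analyse a Nyström method for scattering. They remove a singularity with a *floating cut-off that shrinks with the mesh*, and they handle the nodes where no good estimate holds by counting them. Here a similar cut-off appears only in the proof. It removes the kink from an $O(h)$ neighbourhood of a Lipschitz surface that follows all but a few markers. We also use their passage from a surface to periodic functions through two families of cut-offs.

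The other borrowed ideas are relative energy [6], Lipschitz truncation [1], and Fischer and Hensel's idea [10] of moving the kink of a comparison velocity to the perturbed interface.

## 2. The problem, the scheme and the theorem

Let $d\in\{2,3\}$, $n=d-1$, $\Omega=\mathbb R^d/\mathbb Z^d$, $\mu>0$ and $\rho\ge0$. The reference membrane $M\subset\mathbb R^d$ is a smooth closed connected hypersurface. On $M$, the symbol $\nabla$ denotes the tangential gradient. The equations are

$$
\rho(u_t+u\cdot\nabla u)+\nabla p-\mu\Delta u=g+\int_M F(s,t)\,\delta(x-X(s,t))\,ds,\qquad \operatorname{div}u=0,\qquad X_t=u(X,t). \tag{1}
$$

Here $g$ is a body force, possibly zero. The elastic force is defined by $\int_MF\cdot y=-\int_MW'(\nabla X):\nabla y$ for all smooth $y$. If $\rho=0$, exact and discrete velocities are normalized to have mean zero.

**(A1) The solution.** The map $X:M\times[0,T]\to\mathbb R^d$ is smooth, and $X(\cdot,t)$ embeds $M$ in $\Omega$ with image $\Gamma(t)$. The velocity $u$ is continuous. The functions $u,p,g$ are smooth in $(x,t)$ up to the moving interface from either side.

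As usual in error analysis, the existence of such a solution is a hypothesis. For well-posedness theory see [18] and its references.

**(A2) The elastic energy.** The function $W:\mathbb R^{d\times d}\to\mathbb R$ is smooth on a neighbourhood $\mathcal O$ of the range of $\nabla X$. The map $W'$ is defined everywhere, is the derivative of $W$ on $\mathcal O$, and satisfies $|W'(Q)|\le C(1+|Q|)$. With $W(Q|P)=W(Q)-W(P)-W'(P):(Q-P)$,

$$
W(Q|P)\le C|Q-P|^2\ \text{ for all }P,Q,\qquad W(Q|P)\ge c|Q-P|^2\ \text{ for }P\in\mathcal O\text{ and all }Q,
$$

where $c>0$.

This includes the Hookean energy $\frac12|P|^2$. It also includes springs with rest length, $\frac12(|P|-\ell)^2$, if the exact solution is under tension, that is, $|\nabla X|>\ell$. In that case set $W'(0)=0$; one has $W(Q|P)\ge\frac12(1-\ell/|P|)|Q-P|^2$.

**(A3) The delta function.** We take $\delta_h(x)=h^{-d}\prod_i\phi(x_i/h)$, where $\phi$ is Lipschitz, has compact support, and satisfies

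$$
\sum_{j\in\mathbb Z}\phi(r-j)=1,\qquad \sum_{j\in\mathbb Z}(r-j)\phi(r-j)=0\qquad(r\in\mathbb R).
$$

Peskin's standard four-point function satisfies (A3).

**(A4) The meshes.** The fluid grid is $h\mathbb Z^d/\mathbb Z^d$ with $1/h\in\mathbb N$. The membrane mesh $M_h$ is a shape-regular, quasi-uniform polygon or triangulation with vertices $s_k\in M$ and mesh size comparable to $h$. Closest-point projection maps it bijectively onto $M$.

We identify nodal values with piecewise linear functions on $M_h$ and with their lifts to $M$. Let $\xi_k$ be the nodal basis and $I_h$ the nodal interpolation. The force on marker $k$ in configuration $Y$ is

$$F_k[Y]=-\int_{M_h}W'(\nabla Y)\nabla\xi_k .$$

Let $D_i^0$ and $D_i^+$ be the centred and forward differences, $\nabla_h=(D_i^+)_i$, and $\Delta_h$ the usual $(2d+1)$-point Laplacian. Put

$$
N(a)b=\tfrac12\sum_i\big(a_iD_i^0b+D_i^0(a_ib)\big),\qquad Jv(y)=\sum_x v(x)\,\delta_h(x-y)\,h^d .
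$$

Data are transferred to the grid by a local averaging operator $R$. To obtain $(Rw)_i(x)$, convolve $w_i$ with the tensor-product hat function of the grid, normalized to have integral one. Then average over $\{x+y:\ y_i=0,\ |y_j|\le h\text{ for }j\ne i\}$.

We use the spatial discretization of [15] with first-order time stepping. With $t_m=m\tau$,

$$
\begin{aligned}
&\rho\Big(\frac{u^{m+1}-u^m}{\tau}+N(u^m)u^m\Big)+D^0p^{m+1}-\mu\Delta_hu^{m+1}=Rg(t_m)+\sum_kF_k[Y^m]\,\delta_h(\cdot-Y_k^m),\\
&D^0\cdot u^{m+1}=0,\qquad Y_k^{m+1}=Y_k^m+\tau\,Ju^{m+1}(Y_k^m).
\end{aligned}\tag{2}
$$

The initial values are $u^0=Ru(0)$ and $Y^0=I_hX(0)$. Each step is a coercive linear problem on the discretely divergence-free fields, so $u^{m+1}$ is uniquely determined.

**Theorem 1.** *Assume (A1)–(A4). There are $C,c_0,h_0>0$ such that, for $h\le h_0$ and $0<\tau\le c_0h^{d-1}$,*

$$
\max_m\|Y^m-X(t_m)\|_{H^1(M)}+\rho^{1/2}\max_m\|Ju^m-u(t_m)\|_{L^2}+\Big(\sum_m\tau\|Ju^m-u(t_m)\|_{L^2}^2\Big)^{1/2}\le Ch^{1/2},
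$$

$$
\Big(\sum_m\tau\|Ju^m-u(t_m)\|_{H^1}^2\Big)^{1/2}\le Ch^{1/4},\qquad \max_{m,k}|Y_k^m-X(s_k,t_m)|\le Ch^{1/2}|\log h|^{(d-2)/2}.
$$

*Here $m$ ranges over $0\le t_m\le T$. The constants depend only on the exact solution, $T,M,\rho,\mu,g,W,\phi$ and the mesh regularity.*

### Conventions

We write $\|\cdot\|_q$ for the $L^q$ norm on $\Omega$, on $M$, or on the grid with weight $h^d$, and $\|\cdot\|=\|\cdot\|_2$. The grid inner product is $\langle\cdot,\cdot\rangle$, and

$$\|v\|_*^2=\|v\|^2+\|\nabla_hv\|^2 .$$

For a set $S$ of markers, $|S|=h^n\#S$. For a sequence, $\dot y^m=(y^{m+1}-y^m)/\tau$. Put

$$X_h=I_hX,\qquad e^m=Y^m-X_h(t_m),\qquad \eta_m^2=h+\|e^m\|_{H^1(M)}^2 .$$

The proof is by induction on $m$. In Sections 4–7 we assume $\tau\le h^n$ and

$$\eta_j^2\le Kh\qquad(0\le j\le m), \tag{3}$$

where $K\ge1$ is chosen at the end. **The constants in $\lesssim$ and $O(\cdot)$, and those denoted $C$, never depend on $K,h,\tau,m$. The threshold $h_0$ may depend on $K$.** We omit the index $m$ when possible.

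## 3. Estimates on the two meshes

The standard surface finite element estimates [8] say that area elements and tangential gradients on $M_h$ and $M$ agree up to relative error $O(h)$. Also $\|I_hf-f\|_{W^{1,\infty}}\lesssim h\|f\|_{C^2}$. Write $F_k=F_k[X_h(t)]$. It follows that, for piecewise linear $y$,

$$
\Big|\sum_kF_k\cdot y_k-\int_MF\cdot y\Big|\lesssim h\|\nabla y\|_1,\qquad |F_k|+|\partial_tF_k|\lesssim h^n. \tag{4}
$$

The second bound follows by taking nodal basis functions in the first bound and in its analogue for $\partial_tF_k$.

The operator $JR$ reproduces affine functions and uses only values within a distance $C_\phi h$. It is uniformly bounded on $L^2$, $H^1$ and $W^{1,\infty}$. Inverse estimates and the embedding $H^1\subset L^6$, applied to multilinear interpolants, give

$$
\|Jv\|_{H^1}\lesssim\|v\|_*,\quad \|Jv\|_\infty\lesssim h^{-d/6}\|v\|_*,\quad \|\nabla Jv\|_\infty\lesssim h^{-d/2}\|v\|_*,\quad \|v\|_3^2\lesssim\|v\|\,\|v\|_* . \tag{5}
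$$

By the divergence theorem on $x+[-h,h]^d$, if $\operatorname{div}w=0$ then $D^0\cdot Rw=0$. Each component of the adjoint $R^*v$ is an average of translates of the multilinear interpolant of that component of $v$. Hence $R$ preserves means, and

$$|\langle R\operatorname{div}E,v\rangle|\lesssim\|E\|\,\|v\|_*,\qquad |\langle Rf,v\rangle|\lesssim\|f\|_{3/2}\|v\|_3 . \tag{6}$$

A *local average* is a map $\mathcal Af(x)=\int\kappa(y)f(x+hy)\,dy$ into grid functions. Here $\kappa$ is a fixed bounded function with compact support and integral one. Local averages are uniformly bounded in $L^2$. Each component of $R$ is a local average, and $D_j^+(Rw)_i$ and $D_j^0(Rw)_i$ are local averages of $\partial_jw_i$.

**Lemma 2.** *Let $f=f_0\circ\Theta$, where $f_0$ is bounded and Lipschitz on each side of $\Gamma(t)$, and $\Theta$ is a uniformly bi-Lipschitz map of $\Omega$. For every local average $\mathcal A$ and for $D_i\in\{D_i^+,D_i^0\}$,*

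$$
\Big|\int fJv-\langle\mathcal Af,v\rangle\Big|+\Big|\int f\,\partial_iJv-\langle\mathcal Af,D_iv\rangle\Big|\lesssim h^{1/2}\|v\|_* .
$$

*Proof.* Two local averages of $f$ differ by $O(h)$, except at the $O(h^{-n})$ grid points within $Ch$ of $\Theta^{-1}\Gamma$. There they differ by $O(1)$. So their difference has norm $O(h^{1/2})$, and it suffices to express each term through a local average.

Clearly $\int fJv=\langle\delta_h*f,v\rangle$. Next put $\phi_1(r)=\sum_{j\ge0}\phi'(r-j)$. By (A3) this function is bounded and compactly supported. In one dimension, summation by parts gives

$$(Jv)'(y)=\sum_jD^+v(jh)\,\phi_1(j-y/h).$$

Taking $v$ linear shows that $\int\phi_1=1$. By taking tensor products, $\int f\partial_iJv=\langle\mathcal A_if,D_i^+v\rangle$ for a local average $\mathcal A_i$. Finally, $\langle\mathcal Af,D_i^0v\rangle=\langle\mathcal A'f,D_i^+v\rangle$, where $\mathcal A'$ is the mean of $\mathcal A$ and a shift of $\mathcal A$. ∎

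The next trace inequality allows the points to cluster below a scale $\varrho$.

**Lemma 3.** *Let $\varrho\ge h$. Suppose the points $y_k\in\Omega$, $k\in S$, satisfy $|s_k-s_l|\le C(\operatorname{dist}(y_k,y_l)+\varrho)$ for all $k,l\in S$. Then*

$$
\sum_{k\in S}h^n|Jv(y_k)|\lesssim|S|^{1/2}\big(|S|^{1/2}+\varrho^nh^{-n/2}\big)^{1/2}\|v\|_* .
$$

*If $\varrho=h$, then also $\big(\sum_{k\in S}h^n|Jv(y_k)|^3\big)^{1/3}\lesssim\|v\|_*$.*

*Proof.* Let $\tilde v$ be the multilinear interpolant of $|v|$, and let $f=\sum_{k\in S}h^{n-d}1_{B(y_k,C'h)}$ with $C'$ large. The first sum is at most $C\int\tilde vf\lesssim\|v\|_*\|f\|_{H^{-1}}$.

For $d=2,3$, the Green function of $1-\Delta$ on $\Omega$ is $O(\operatorname{dist}^{-n/2})$. Hence

$$\|f\|_{H^{-1}}^2\lesssim\sum_{k\in S}h^n\sum_{l\in S}h^n\big(h+\operatorname{dist}(y_k,y_l)\big)^{-n/2}.$$

In the inner sum, the indices with $|s_k-s_l|\le2C\varrho$ contribute $O(\varrho^nh^{-n/2})$. For the others, $\operatorname{dist}(y_k,y_l)\gtrsim|s_k-s_l|$. The $j$-th nearest vertex to $s_k$ is at distance $\gtrsim hj^{1/n}$. So these indices contribute at most $C\sum_{j\le\#S}h^{n/2}j^{-1/2}\lesssim|S|^{1/2}$. This proves the first claim.

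If $\varrho=h$, the bound becomes $C|S'|^{3/4}\|v\|_*$ for every subset $S'\subset S$. Therefore the $j$-th largest value of $|Jv(y_k)|$ is $O((jh^n)^{-1/4}\|v\|_*)$. Summing the cubes gives the second claim. ∎

## 4. A Lipschitz surface that follows most markers

We need a Lipschitz truncation that depends stably on the function being truncated. Metric projection provides one.

**Lemma 4.** *Fix $\lambda>0$. Let $\Pi$ be the nearest-point projection in $L^2(\mathbb R^n/\mathbb Z^n)$ onto the closed convex set of real $\lambda$-Lipschitz functions. For Lipschitz $f,f_1,f_2$:*

1. *$\|\Pi f_1-\Pi f_2\|_q\le\|f_1-f_2\|_q$ for $q=2$ and $q=3/2$.*
2. *$\|\Pi f\|\le\|f\|$ and $\|\nabla\Pi f\|\le\|\nabla f\|$.*
3. *The set $\{\Pi f\ne f\}$ has measure at most $\lambda^{-2}\|\nabla f\|^2$.*

*Proof.* (1) We use a standard argument, cf. [4]. Put $z_i=\Pi f_i$ and $y=\theta(z_1-z_2)$, where $\theta\in C^1$ and $0\le\theta'\le1$. The gradients of $z_1-y$ and $z_2+y$ are convex combinations of $\nabla z_1$ and $\nabla z_2$. So both functions are $\lambda$-Lipschitz. Adding the variational inequalities of the two projections gives

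$$\int(z_1-z_2)y\le\int(f_1-f_2)y.$$

For $q=2$, take $\theta(r)=r$. For $q=3/2$, take a small multiple of $r(\varepsilon+r^2)^{-1/4}$, cancel the multiple, and let $\varepsilon\to0$. Then apply Hölder's inequality.

(2) We have $\Pi0=0$, and $\Pi$ commutes with translations. Apply (1) to $f$ and its translates.

(3) Put $z=\Pi f$. By (2), it suffices to show that $|\nabla z|=\lambda$ almost everywhere on $\{z\ne f\}$. Suppose that $z(x)<f(x)$ and that $z$ is differentiable at $x$ with $|\nabla z(x)|<\lambda$. The function

$$D(y)=z(y)-z(x)+\lambda\operatorname{dist}(x,y)$$

is positive for $y\neq x$ near $x$. It is nondecreasing along minimizing geodesics from $x$, so it is positive for all $y\ne x$. Hence the sets $\{D<\varepsilon\}$ shrink to $x$ as $\varepsilon\to0$. For small $\varepsilon$, the $\lambda$-Lipschitz function

$$z+(\varepsilon-D)_+=\max\{z,\ z(x)+\varepsilon-\lambda\operatorname{dist}(x,\cdot)\}$$

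is strictly closer to $f$ than $z$ is. This is a contradiction. The case $z(x)>f(x)$ is symmetric. ∎

Cover $M$ by finitely many charts with images compactly contained in $(0,1)^n$. Take a subordinate partition of unity $\omega_i$. Take cut-offs $\tilde\omega_i$, supported in the charts and equal to one on $\operatorname{supp}\omega_i$. Regard $\omega_ie$ as a periodic function in its chart and define, componentwise,

$$z=\sum_i\tilde\omega_i\,\Pi(\omega_ie),\qquad Z=X+z,\qquad Z_k=Z(s_k).$$

Then $\|z\|_{W^{1,\infty}}\le C(\lambda+\|e\|)$, with $C$ independent of $\lambda$.

In a fixed tubular neighbourhood of $\Gamma(t)$, let $\sigma(x,t)$ be the signed distance to $\Gamma(t)$. Let $s(x,t)\in M$ be the label of the closest point. Choose a cut-off $\chi_0$, equal to one near $0$, so that $\chi_0(\sigma)$ is supported in this neighbourhood. At $t=t_m$ put

$$\hat z=\chi_0(\sigma)\,z\circ s,\qquad \Phi=\mathrm{id}+\hat z .$$

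Fix $\lambda$ so small that $\operatorname{Lip}\hat z\le1/9$ whenever $\|e\|\le\lambda$. By (3), this holds for small $h$. Then $\Phi$ is bi-Lipschitz and $Z=\Phi\circ X$. Write

$$\Theta=\Phi^{-1}=\mathrm{id}-\zeta,\qquad\text{so that }\zeta=\hat z\circ\Theta .$$

Lemma 4 gives

$$
\operatorname{Lip}\zeta\le\tfrac18,\qquad \|z\|_{H^1}+\|\hat z\|_{H^1}+\|\zeta\|_{H^1}\lesssim\eta,\qquad \|\dot\zeta^{m-1}\|_{3/2}\lesssim\|\dot e^{m-1}\|_{3/2}+\eta_m\quad(m\ge1). \tag{7}
$$

For the last bound, use $|\zeta^m-\zeta^{m-1}|\circ\Phi^m\lesssim|\hat z^m-\hat z^{m-1}|$ and

$$\|\hat z^m-\hat z^{m-1}\|_{3/2}\lesssim\|z^m-z^{m-1}\|_{3/2}+\tau\|z^m\|_{H^1}.$$

Call marker $k$ *good* if $|Y_k-Z_k|\le h$, and *bad* otherwise. Let $B$ be the set of bad markers. Then

$$|B|\lesssim\eta^2. \tag{8}$$

To see this, let $k\in B$ and take a simplex with vertex $s_k$. If $|\nabla e|\le1$ there, then $e-z$ is $C$-Lipschitz on the simplex, and so it is nonzero on a subset of measure $\gtrsim h^n$. Thus in every case the integral of $1_{\{e\ne z\}}+|\nabla e|^2$ over the simplex is $\gtrsim h^n$. Sum over $k\in B$ and use Lemma 4(3).

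For a grid function $v$, let $\beta_k$ be the Lipschitz constant of $Jv$ on the ball of radius $C_1h$ about $Z_k$. Choose $C_1$ so that this ball contains the $h$-neighbourhood of the image under $Z$ of every simplex at $s_k$. These balls have bounded overlap, because $Z$ is bi-Lipschitz. Hence

$$\sum_kh^n\beta_k^2\lesssim h^{-1}\|v\|_*^2. \tag{9}$$

## 5. Removing the kink with a floating cut-off

Let $\nu=\nabla\sigma$. Since $u$ is continuous and divergence free, the jump of $\nabla u$ from $\sigma<0$ to $\sigma>0$ has the form $a\otimes\nu$ with $a\cdot\nu=0$. Extend $a$ constantly along normals and set

$$\Psi=\tfrac12\chi_0(\sigma)\,\sigma_+^2\,(a\otimes\nu-\nu\otimes a),\qquad U=u-\operatorname{div}\Psi .$$

The divergence is taken by rows. Near $\Gamma$, the field $\operatorname{div}\Psi$ equals $\sigma_+a$ plus $\sigma_+^2$ times a smooth field. So $\nabla U$ has no jump. Since $\Psi$ is antisymmetric,

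$$\|U\|_{W^{2,\infty}}\lesssim1,\qquad \operatorname{div}U=0,\qquad U(X,t)=X_t . \tag{10}$$

Let $r$ range over the dyadic numbers. Choose $\chi_1\in C_c^\infty(\frac12,2)$ with $\sum_r\chi_1(\cdot/r)=1$ on $(0,\infty)$. The pieces $\Psi_r=\chi_1(\sigma/r)\Psi$ are smooth, vanish for large $r$, and satisfy

$$|\partial_{x,t}^\alpha\Psi_r|\lesssim r^{2-|\alpha|}\qquad(|\alpha|\le3).$$

Let $\zeta_r$ be a standard mollification of $\zeta$ with radius $r$, and let $\Theta_r=\mathrm{id}-\zeta_r$. With $\Lambda=5(C_\phi+1)$, define

$$
\widetilde\Psi[t,\zeta]=\sum_{r\ge\Lambda h}\Psi_r(\cdot,t)\circ\Theta_r,\qquad w^m=U(t_m)+\operatorname{div}\widetilde\Psi[t_m,\zeta^m]. \tag{11}
$$

The pieces below the grid scale are removed, and the others are moved so that they surround $Z(M)$. We set $w^{-1}=w^0$, $\eta_{-1}=\eta_0$ and $\dot e^{-1}=0$, and write $\delta_{m0}$ for the Kronecker symbol.

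**Lemma 5.** *The field $w=w^m$ has the following properties.*

1. *$\operatorname{div}w=0$, $\int w=\int u$, and $\|w\|_{W^{1,\infty}}\lesssim1$.*
2. *$w=U$ within distance $(C_\phi+1)h$ of $Z(M)$.*
3. *$\|w-u\|+\|\nabla w-(\nabla u)\circ\Theta\|\lesssim\eta$.*
4. *$\dot w^{m-1}=u_t(t_m)+\operatorname{div}E_1+E_2$, where*
$$\|E_1\|\lesssim\eta_m,\qquad\|E_2\|_{3/2}\lesssim\|\dot e^{m-1}\|_{3/2}+\eta_m+\delta_{m0}.$$

*Proof.* We have $|\Theta_r-\Theta|\le r/8$. So the segment from $\Theta x$ to $\Theta_rx$ meets $\operatorname{supp}\Psi_r$ only if $x$ lies in

$$\mathcal S_r=\{x:\ r/4\le\operatorname{dist}(\Theta x,\Gamma)\le4r\}.$$

These sets have bounded overlap. Since $|\nabla^2\zeta_r|\lesssim1/r$, the first and second derivatives of $\Psi_r\circ\Theta_r$ are bounded by $C1_{\mathcal S_r}$. With antisymmetry, this proves (1).

The map $\Theta$ is $\frac98$-Lipschitz and sends $Z(M)$ to $\Gamma$. So a point within $\Lambda h/5$ of $Z(M)$ lies in no $\mathcal S_r$ with $r\ge\Lambda h$. This proves (2).

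Let $\mathcal M$ be the Hardy–Littlewood maximal operator and put $G=\mathcal M|\nabla\zeta|$. Then $\|G\|\lesssim\eta$, and

$$r^{-1}|\zeta_r-\zeta|+|\nabla\zeta_r|+r|\nabla^2\zeta_r|\lesssim G .$$

The chain rule gives

$$|\nabla^j(\Psi_r\circ\Theta_r)-(\nabla^j\Psi_r)\circ\Theta|\lesssim G\,1_{\mathcal S_r}\qquad(j=1,2).$$

The omitted sum $\sum_{r<\Lambda h}(\nabla^j\Psi_r)\circ\Theta$ is bounded and is supported on a set of measure $O(h)$. The functions $U$, $\nabla U$ and $u$ are Lipschitz, so composition with $\Theta$ changes them by $O(|\zeta|)$. This proves (3).

For $m=0$, statement (4) holds with $E_1=0$ and $E_2=-u_t(0)$. For $m\ge1$, use $w-u=\operatorname{div}(\widetilde\Psi-\Psi)$ and take

$$E_1=\frac1\tau\int_{t_{m-1}}^{t_m}\big(\partial_t\widetilde\Psi[t,\zeta^m]-\partial_t\Psi(t)\big)\,dt,$$

$$E_2=\Big(\frac{u(t_m)-u(t_{m-1})}\tau-u_t(t_m)\Big)+\frac1\tau\operatorname{div}\big(\widetilde\Psi[t_{m-1},\zeta^m]-\widetilde\Psi[t_{m-1},\zeta^{m-1}]\big).$$

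The functions $\partial_t\Psi_r$ and $\partial_t\Psi$ are uniformly Lipschitz in $x$, and $|\partial_t\Psi_r|\lesssim r$. Therefore $|E_1|\lesssim\sum_{r\lesssim1}rG+h+|\zeta|$, and $\|E_1\|\lesssim\eta_m$.

The first part of $E_2$ is bounded, and is $O(\tau)$ outside a layer of width $O(\tau)$. Its $L^2$ norm is thus $O(\tau^{1/2})$.

For the second part, join $\zeta^{m-1}$ to $\zeta^m$ by a straight segment $\zeta^\theta$, $0\le\theta\le1$. Each $\zeta^\theta$ is $\frac18$-Lipschitz, so the support statement above still applies. The second part is the integral over $\theta$ of

$$-\sum_{r\ge\Lambda h}\operatorname{div}\Big(\sum_i(\dot\zeta^{m-1}_r)_i\,(\partial_i\Psi_r)\circ(\mathrm{id}-\zeta_r^\theta)\Big).$$

Each summand is at most $C(|\dot\zeta_r^{m-1}|+r|\nabla\dot\zeta_r^{m-1}|)\lesssim\mathcal M|\dot\zeta^{m-1}|$, and the supports have bounded overlap. The maximal inequality in $L^{3/2}$ and (7) finish the proof. ∎

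## 6. Consistency

Define the velocity error by

$$v^{j+1}=u^{j+1}-Rw^j\qquad(-1\le j\le m).$$

It is discretely divergence free, and it has mean zero if $\rho=0$. From now on, $v=v^{m+1}$. The marker equation becomes

$$
\dot e=V+b,\qquad V_k=Jv(Y_k),\qquad b_k=JRw(Y_k)-\frac{X(s_k,t_{m+1})-X(s_k,t_m)}{\tau}. \tag{12}
$$

**Lemma 6.** *For small $h$,*

$$\|b\|_{H^1}\lesssim\eta,\qquad \|V1_{B^c}\|_3\lesssim\|v\|_*,\qquad\|V1_B\|_q\lesssim\eta^{2/q}h^{-d/6}\|v\|_*\quad(1\le q\le2),$$

$$\|\dot e\|_{3/2}\lesssim\|v\|_*+\eta,\qquad\|\dot e\|^2\lesssim K\|v\|_*^2+\eta^2,\qquad\|\nabla\dot e\|^2\lesssim Kh^{-n}\|v\|_*^2+\eta^2 .$$

*Proof.* Write $X_k=X(s_k,t_m)$. By (10), up to a term of $H^1$ norm $O(\tau)$,

$$b_k=\big(U(Y_k)-U(X_k)\big)+(JRU-U)(Y_k)+JR(w-U)(Y_k).$$

The first term is $O(|e_k|)$. Its difference along an edge $kl$ is $O(|e_k-e_l|+h|e_k|)$, because $U\in W^{2,\infty}$. So its $H^1$ norm is $O(\eta)$.

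The second term has $H^1$ norm $O(h)$, because $\|JRU-U\|_{W^{1,\infty}}\lesssim h$.

The third term vanishes at every good marker, by Lemma 5(2). On a simplex with a bad vertex, it and its gradient are $O(1+|\nabla e|)$, by Lemma 5(1). These simplices have total measure $O(\eta^2)$, by (8). This proves $\|b\|_{H^1}\lesssim\eta$.

The good markers satisfy the hypothesis of Lemma 3 with $\varrho=h$. This bounds $V1_{B^c}$. The bound for $V1_B$ follows from (5) and (8). Since $\eta^{4/3}h^{-1/2}\le K^{2/3}h^{1/6}\le1$ and $\eta^2h^{-1}\le K$, the first two bounds on $\dot e$ follow.

On a simplex at $s_k$ whose vertices are all good, $|\nabla V|\lesssim\beta_k$. On the other simplices, $|\nabla V|\lesssim\|\nabla Jv\|_\infty(1+|\nabla e|)$. By (5), (8) and (9),

$$\|\nabla V\|^2\lesssim(h^{-1}+h^{-d}\eta^2)\|v\|_*^2\lesssim Kh^{-n}\|v\|_*^2.\qquad∎$$

Put $\bar w=Rw^{m-1}$. The residual in the fluid equation, with the force placed at the points $Z_k$, is

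$$
\mathcal R=\rho\langle R\dot w^{m-1}+N(\bar w)\bar w,v\rangle+\mu\langle\nabla_hRw,\nabla_hv\rangle-\langle Rg,v\rangle-\sum_kF_k\cdot Jv(Z_k).
$$

The operator $N(a)$ is skew-adjoint for every grid field $a$. If $a$ and $\nabla_ha$ are uniformly bounded, summation by parts gives, for every grid field $y$,

$$|\langle N(y)a,v\rangle|+|\langle N(a)y,v\rangle|\lesssim\|y\|\,\|v\|_* . \tag{13}$$

**Lemma 7.** *We have*

$$|\mathcal R|\lesssim(\eta_m+\eta_{m-1}+\delta_{m0})\|v\|_*+\rho\|v^m\|_*\|v\|_3 .$$

*Proof.* Write $\simeq$ for equality up to a constant times the asserted bound. By (4) and (9),

$$\sum_kF_k\cdot Jv(Z_k)\simeq\int_MF\cdot I_h(Jv\circ Z)\simeq\int_MF\cdot Jv(Z).$$

Indeed, both errors are at most $Ch\sum_kh^n\beta_k\lesssim h^{1/2}\|v\|_*$.

Put $f=\rho(u_t+u\cdot\nabla u)-g$ and $\Sigma=\mu\nabla u-p\,\mathrm{Id}$. Both are bounded. Testing (1) at time $t_m$ with $Jv\circ\Phi$ gives

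$$
\int_MF\cdot Jv(Z)=\int f\cdot(Jv\circ\Phi)+\int\Sigma:\nabla(Jv\circ\Phi)\simeq\int f\cdot Jv+\int(\Sigma\circ\Theta):\nabla Jv . \tag{14}
$$

For the first integral we used $\|Jv\circ\Phi-Jv\|\lesssim\|\nabla Jv\|$ in the sharper $L^1$ form

$$\|Jv\circ\Phi-Jv\|_1\lesssim\|\hat z\|\,\|\nabla Jv\| .$$

This follows by integrating along the bi-Lipschitz maps $\mathrm{id}+\theta\hat z$, $0\le\theta\le1$. For the second integral we changed variables, with error $O(\|\nabla\hat z\|\,\|\nabla Jv\|)$.

We now match the right side of (14) with the terms of $\mathcal R$.

*Pressure.* Lemma 2 and $D^0\cdot v=0$ give $\int(p\circ\Theta)\operatorname{div}Jv\simeq0$.

*Viscosity.* The entries of $\nabla_hRw$ are local averages of those of $\nabla w$. Lemmas 5(3) and 2 give

$$\langle\nabla_hRw,\nabla_hv\rangle\simeq\int((\nabla u)\circ\Theta):\nabla Jv .$$

*Body force.* Lemma 2 gives $\langle Rg,v\rangle\simeq\int g\cdot Jv$.

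*Time derivative.* Use Lemma 5(4), (6), Lemma 6 at step $m-1$ if $m\ge1$, and Lemma 2. They give

$$\rho\langle R\dot w^{m-1},v\rangle\simeq\rho\langle Ru_t,v\rangle\simeq\rho\int u_t\cdot Jv .$$

*Convection.* We have $\|\bar w-Ru\|\lesssim\eta_{m-1}$. By (13) we may therefore replace $\bar w$ by $Ru$. Since $u$ is Lipschitz and $D^0\cdot Ru=0$, the discrete product rule gives

$$N(Ru)Ru=\sum_iu_iD_i^0Ru+O(h).$$

Each component of $u_iD_i^0Ru$ is a local average of the same component of $u_i\partial_iu$, up to $O(h)$. Lemma 2 gives $\langle N(\bar w)\bar w,v\rangle\simeq\int(u\cdot\nabla u)\cdot Jv$. ∎

## 7. The work done at bad markers

The scheme applies forces at $Y_k$, while Lemma 7 places them at $Z_k$. The discrepancy is

$$\mathcal I=\sum_kF_k\cdot\big(Jv(Y_k)-Jv(Z_k)\big).$$

In three dimensions, a direct estimate loses a factor $K^{1/2}$, because the bad markers might gather in one grid cell. That would give convergence only for a short time. We show instead that the troublesome part of $\mathcal I$ is the time difference of a small quantity.

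**Lemma 8.** *There are numbers $H^j$, depending only on $e^j$, $t_j$ and the mesh, with $|H^j|\lesssim h^{3/10}\eta_j^2$ whether or not (3) holds. Under (3), for small $h$,*

$$|\mathcal I-\dot H^m|\lesssim\eta_m\|v\|_*+\eta_m^2+\eta_{m+1}^2+Kh^{1/2}\|v\|_*^2 .$$

*Proof.* In either dimension, (9) gives

$$\sum_{k\notin B}h^n|Jv(Y_k)-Jv(Z_k)|\le h\sum_kh^n\beta_k\lesssim h^{1/2}\|v\|_* . \tag{15}$$

Lemma 3 and (8) give

$$\sum_{k\in B}h^n|Jv(Z_k)|\lesssim\eta\|v\|_* . \tag{16}$$

If $d=2$, Lemma 6 gives $\|V1_B\|_1\lesssim\eta^2h^{-1/3}\|v\|_*\le\eta\|v\|_*$ for small $h$. So $H=0$ works. For the rest of the proof let $d=3$.

**Step 1: definition of $H$.** Let $P_L=\exp(L^2\Delta_M)$ be the heat semigroup on $M$. For $L\le1$ and $1\le q\le3$,

$$
\|P_Ly\|_\infty\lesssim L^{-2/q}\|y\|_q,\qquad\|\nabla P_Ly\|_\infty\lesssim L^{-1}\|\nabla y\|,\qquad\sum_{L\text{ dyadic}}L^{-2}\|y-P_Ly\|^2\lesssim\|\nabla y\|^2. \tag{17}
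$$

The first estimate is the heat kernel bound on a closed surface [7]. The second follows from the first and from $|\nabla P_Ly|^2\le CP_L|\nabla y|^2$, see [2]. The third follows from the spectral theorem and $\sum_LL^{-2}(1-\exp(-L^2x))^2\lesssim x$.

Let $\mathcal L$ be the set of dyadic $L\in[h^{9/20},h^{2/5}]$, so that $\#\mathcal L\gtrsim|\log h|$. For $L\in\mathcal L$ put

$$f^L=I_h(e-P_Le),\qquad\alpha_L=L^{-2}\|f^L\|^2 .$$

We have $\|I_hP_Le-P_Le\|_\infty\lesssim hL^{-1}\|\nabla e\|$ and $L\ge h^{1/2}$. With (17), this gives

$$\sum_{L\in\mathcal L}\alpha_L\lesssim\|\nabla e\|^2 . \tag{18}$$

Take a smooth function $\chi_2$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set $\gamma(y)=\chi_2(|y|/h^{1/2})\,y$. Then

$$|\gamma(y)|\le h^{-1/2}|y|^2,\qquad|\gamma'|\lesssim1,\qquad|\gamma''|\lesssim h^{-1/2}.$$

At each time level define

$$H=\frac1{\#\mathcal L}\sum_{L\in\mathcal L}\sum_kF_k\cdot\gamma(f_k^L).$$

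By (4) and (18), $|H|\lesssim h^{-1/2}h^{4/5}\eta^2=h^{3/10}\eta^2$.

**Step 2: decomposition.** Fix $L\in\mathcal L$. Put $f=f^L$, $\theta_k=\gamma'(f_k)$ and $A=\{k:|f_k|>h^{1/2}\}$. The matrix $\theta_k$ vanishes for $k\notin A$, and is the identity when $|f_k|\ge2h^{1/2}$. For small $h$, Chebyshev's inequality gives

$$|A|\lesssim L^2\alpha_L/h\lesssim KL^2\le h^{3/4}. \tag{19}$$

By (12), $V_k=\dot f_k+P_L\dot e(s_k)-b_k$. Hence

$$\mathcal I=\sum_kF_k\cdot\theta_k\dot f_k+\mathcal I_1+\mathcal I_2+\mathcal I_3,$$

where

$$
\begin{aligned}
\mathcal I_1&=\sum_kF_k\cdot(\mathrm{Id}-\theta_k)\big(V_k-Jv(Z_k)\big),\\
\mathcal I_2&=-\sum_kF_k\cdot\theta_k\big(Jv(Z_k)+b_k\big),\\
\mathcal I_3&=\sum_kF_k\cdot\theta_k\,P_L\dot e(s_k).
\end{aligned}
$$

**Step 3: the three remainders.** For $\mathcal I_1$, by (15) and (16), we only need to bound $\sum_{k\in S}h^2|V_k|$, where $S=\{k\in B:|f_k|\le2h^{1/2}\}$.

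By (17), $\|\nabla P_Le\|_\infty\lesssim K^{1/2}h^{1/20}$. So $X+P_Le$ is uniformly bi-Lipschitz for small $h$. Since $Y_k=(X+P_Le)(s_k)+f_k$, Lemma 3 applies to $S$ with $\varrho=h^{1/2}$. It gives $\sum_{k\in S}h^2|V_k|\lesssim|B|^{1/2}\|v\|_*$. Thus

$$|\mathcal I_1|\lesssim\eta\|v\|_* .$$

For $\mathcal I_2$, use Hölder's inequality, the $L^3$ bound of Lemma 3 at the points $Z_k$, the bound $\|b\|_3\lesssim\|b\|_{H^1}$, and (19). They give

$$|\mathcal I_2|\lesssim|A|^{2/3}(\|v\|_*+\eta)\lesssim h^{1/2}(\|v\|_*+\eta).$$

For $\mathcal I_3$, write $\dot e=(V1_{B^c}+b)+V1_B$. Apply (17) with $q=3$ to the first part and with $q=1$ to the second. By Lemma 6 and (19),

$$
\begin{aligned}
|\mathcal I_3|&\lesssim|A|L^{-2/3}(\|v\|_*+\eta)+|A|L^{-2}\eta^2h^{-1/2}\|v\|_*\\
&\lesssim Kh^{8/15}(\|v\|_*+\eta)+\alpha_L\,\eta^2h^{-3/2}\|v\|_* .
\end{aligned}
$$

For small $h$ we have $Kh^{8/15}\le h^{1/2}$. By (18), the average of the last term over $L\in\mathcal L$ is at most

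$$\frac{C\eta^4h^{-3/2}}{\#\mathcal L}\|v\|_*\le\frac{CK^{3/2}}{\#\mathcal L}\,\eta\|v\|_* .$$

This is $O(\eta\|v\|_*)$ once $h$ is so small that $\#\mathcal L\ge K^{3/2}$.

**Step 4: the time difference.** Taylor's formula and (4) give

$$
\Big|\dot H^m-\frac1{\#\mathcal L}\sum_L\sum_kF_k\cdot\gamma'(f^L_k)\dot f^L_k\Big|\lesssim\eta_{m+1}^2+\tau h^{-1/2}\max_L\|\dot f^L\|^2 .
$$

By (17), $\|\dot f^L\|\lesssim L^{-1}\|\dot e\|\le h^{-1/2}\|\dot e\|$. Since $\tau\le h^2$, Lemma 6 bounds the last term by $Ch^{1/2}(K\|v\|_*^2+\eta^2)$. Averaging the decomposition of Step 2 over $L$ proves the lemma. ∎

## 8. Proof of Theorem 1

Define

$$
\mathcal E^j=\int_{M_h}W\big(\nabla Y^j\,\big|\,\nabla X_h(t_j)\big),\qquad\mathcal F^j=h+\frac\rho2\|v^j\|^2+\mathcal E^j+\frac12\|e^j\|^2-H^j,
$$

and put $\mathcal F^{-1}=\mathcal F^0$. By (A2) and Lemma 8, for small $h$ the quantity $\mathcal F^j$ is comparable to $\eta_j^2+\rho\|v^j\|^2$.

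Since $e^0=0$, we have $\Theta^0=\mathrm{id}$. Lemma 5(3) then gives $\|v^0\|_*^2\lesssim h$ and $\mathcal F^0\lesssim h$. Suppose that $t_{m+1}\le T$ and

$$\eta_j^2+\rho\|v^j\|^2\le Kh\qquad(0\le j\le m). \tag{20}$$

**The membrane.** Put $Q=\nabla Y^m$ and $P=\nabla X_h(t_m)$. By (A2),

$$W(Q+\tau\dot Q)-W(Q)\le\tau W'(Q):\dot Q+C\tau^2|\dot Q|^2 .$$

The matrix $\dot P$ is bounded and $W$ is smooth near $P$. Expanding $W(P+\tau\dot P)$ and $W'(P+\tau\dot P)$, we find that the difference quotient of $W(Q|P)$ is at most

$$
\big(W'(Q)-W'(P)\big):(\dot Q-\dot P)+\big(W'(Q)-W'(P)-W''(P)(Q-P)\big):\dot P+C\tau\big(1+|\dot Q|^2+|Q-P|^2\big).
$$

The first bracket is $O(|Q-P|)$ and the second is $O(|Q-P|^2)$. This follows from smoothness when $Q$ is near $P$, and from the linear growth of $W'$ otherwise.

Now insert $\dot Q-\dot P=\nabla V+\nabla b$ and use Lemma 6. We get

$$\dot{\mathcal E}^m\le-\sum_k\big(F_k[Y^m]-F_k\big)\cdot V_k+C\eta_m^2+CK\tau h^{-n}\|v\|_*^2 . \tag{21}$$

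Lemma 6 also gives

$$
\frac{\|e^{m+1}\|^2-\|e^m\|^2}{2\tau}\le\|e\|_3\|\dot e\|_{3/2}+\frac\tau2\|\dot e\|^2\lesssim\eta_m\|v\|_*+\eta_m^2+K\tau\|v\|_*^2 . \tag{22}
$$

**The fluid.** Test (2) with $v$. The pressure term vanishes, and

$$
\begin{aligned}
&\frac\rho{2\tau}\big(\|v\|^2-\|v^m\|^2+\|v-v^m\|^2\big)+\mu\|\nabla_hv\|^2\\
&\qquad=\sum_k\big(F_k[Y^m]-F_k\big)\cdot V_k+\mathcal I-\mathcal R-\rho\langle N(u^m)u^m-N(\bar w)\bar w,v\rangle .
\end{aligned}\tag{23}
$$

Since $u^m=\bar w+v^m$, the difference of the convection terms is

$$N(v^m)\bar w+N(\bar w)v^m+N(v^m)v^m .$$

By (13), the first two summands contribute $O(\rho\|v^m\|\,\|v\|_*)$. For the third, skew-adjointness gives

$$
\rho|\langle N(v^m)v^m,v\rangle|=\rho|\langle N(v^m)v^m,v-v^m\rangle|\le\frac\rho{2\tau}\|v-v^m\|^2+CK\tau h^{-n}\|v^m\|_*^2 .
$$

Here we used $\|N(v^m)v^m\|\lesssim h^{-d/2}\|v^m\|\,\|v^m\|_*$ and (20).

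The last term in Lemma 7 is handled by (5) and Young's inequality. For any $\varepsilon>0$,

$$\rho\|v^m\|_*\|v\|_3\le\varepsilon\big(\|v^m\|_*^2+\|v\|_*^2\big)+C_\varepsilon\rho\|v\|^2 .$$

There is also a constant $c_1>0$ with

$$\mu\|\nabla_hv\|^2\ge4c_1\|v\|_*^2-C\rho\|v\|^2 .$$

For $\rho>0$ this is immediate. For $\rho=0$ it is the discrete Poincaré inequality.

**Closing the induction.** Add (21), (22) and (23). The terms containing $F_k[Y^m]-F_k$ cancel. Lemmas 7 and 8 and Young's inequality give

$$
\begin{aligned}
\dot{\mathcal F}^m+4c_1\|v^{m+1}\|_*^2\le{}&C\big(\mathcal F^{m-1}+\mathcal F^m+\mathcal F^{m+1}+\delta_{m0}\big)\\
&+\Big(\frac{c_1}2+C_2K\big(\tau h^{-n}+h^{1/2}\big)\Big)\big(\|v^m\|_*^2+\|v^{m+1}\|_*^2\big).
\end{aligned}
$$

Suppose that

$$C_2K\big(c_0+h_0^{1/2}\big)\le c_1/2. \tag{24}$$

The same inequality holds at every earlier step. Multiply by $\tau$, sum over the steps, and use $\tau\le h$. For small $h$, the discrete Gronwall lemma gives

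$$\eta_{m+1}^2+\rho\|v^{m+1}\|^2+\sum_{j=0}^{m+1}\tau\|v^j\|_*^2\le C_3h, \tag{25}$$

where $C_3$ does not depend on $K$.

Now choose the constants in this order. First take $K\ge\max(1,C_3)$, large enough that (20) holds at $j=0$. Then take $c_0\le1$ and $h_0$ so that (24) and the finitely many smallness conditions used above hold. Then (25) implies (20) at step $m+1$. By induction, (25) holds up to time $T$.

**The stated error bounds.** The $H^1(M)$ estimate follows from (25) and $\|X_h-X\|_{H^1}\lesssim h$. The pointwise estimate follows from Sobolev's inequality if $n=1$. If $n=2$, it follows from the finite element inequality $\|e\|_\infty\lesssim|\log h|^{1/2}\|e\|_{H^1}$.

For the velocity, write

$$
Ju^{m+1}-u(t_{m+1})=Jv^{m+1}+JR\big(w^m-u(t_m)\big)+(JR-\mathrm{Id})u(t_m)+\big(u(t_m)-u(t_{m+1})\big).
$$

The first term is controlled by (25). The last two terms are $O(h)$ pointwise. Their gradients are bounded, and are $O(h)$ outside a layer of width $O(h)$. So they are $O(h^{1/2})$ in $H^1$, as is the initial error $(JR-\mathrm{Id})u(0)$.

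The second term is $O(h^{1/2})$ in $L^2$, by Lemma 5(3). For its gradient, it remains to compare $(\nabla u)\circ\Theta$ with $\nabla u$. The segment from $x$ to $\Phi(x)$ can meet $\Gamma$ only if $|\sigma(x)|\le|z(s(x))|$. The set of such $x$ has measure $O(\|z\|_{L^1(M)})$. Hence

$$\|(\nabla u)\circ\Theta-\nabla u\|^2\lesssim\|\nabla u-(\nabla u)\circ\Phi\|^2\lesssim\|\hat z\|^2+\|z\|_{L^1(M)}\lesssim h^{1/2}.$$

This gives the rate $h^{1/4}$ in $H^1$ and completes the proof. ∎
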